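\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\e}{\epsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title[Variations of the error term in the prime number theorem]
{Divisor Sums and Large Variations of Both Signs of the Error Term in the
Prime Number Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the Generalized Riemann Hypothesis, Goldston and Y{\i}ld{\i}r{\i}m showed
that for $h\le N^{1/7-\e}$ the difference $\psi(n+h)-\psi(n)-h$ takes values of
both signs and of size $\gg(h\log N)^{1/2}$ with $N\le n\le 2N$. With no
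hypothesis, we extend the range to $h\le N^{1/5-\e}$ and increase the size by
the factor $(\log(\log N/\log h))^{1/2}$. For $h=N^{o(1)}$ the variations
therefore exceed every fixed multiple of the conjectured standard deviation;
Maier's method gives this for $h\le\exp((\log N)^{1/2-\e})$. Using the Riemann
Hypothesis we also obtain variations of both signs and of size $h^{1/2-\e}$ up
to $h=N^{1/3-\e}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size, in each direction, of
\[
\Delta_h(n)=\psi(n+h)-\psi(n)-h,\qquad \psi(x)=\sum_{m\le x}\Lambda(m).
\]
For natural numbers $N$ and $h=N^{\alpha}$ we put
\[
\Delta^{\pm}(N,h)=\max_{N\le n\le 2N}\bigl(\pm\Delta_h(n)\bigr).
\]
Montgomery and Soundararajan \cite{MS} conjectured that for
$(\log N)^{1+\e}\le h\le N^{1-\e}$ the moments of $\Delta_h$ are those of a
normal variable of variance $h\log(N/h)$. This would imply that, for both signs,
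\begin{equation}\label{goal}
\Delta^{\pm}(N,h)\big/(h\log N)^{1/2}\longrightarrow\infty .
\end{equation}

For very short intervals much more is known, from the matrix method of Maier
\cite{Ma} as developed by Hildebrand and Maier \cite{HM} and by Granville and
Soundararajan. Write $s=\log h/\log\log N$ and $\vartheta(x)=\sum_{p\le x}\log p$.
By \cite[Theorem 1.5]{GS} there is a constant $c>0$ such that, if
$(\log N)^{1+\e}\le h\le\exp(c\sqrt{\log N/\log\log N})$, then for each sign
some $x\in(N,2N)$ satisfies
\begin{equation}\label{GS}
\pm\bigl(\vartheta(x+h)-\vartheta(x)-h\bigr)\ge
h\exp\bigl(-s(\log s+\log\log s+O(1))\bigr).
\end{equation}
This gives \eqref{goal} for $h\le\exp((\log N)^{1/2-\e})$. At the other extreme,
de la Bret\`eche and Fiorilli \cite{BF} found large values of $|\Delta_h(n)|$
along a sequence of pairs with $h\ge n(\log n)^{-O(1)}$.

Between these ranges the known results come from the truncated divisor sum
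\begin{equation}\label{lambda}
\lambda_R(n)=\sum_{d\le R}\xi_d(n),\qquad
\xi_d(n)=\frac{\mu^2(d)}{\phi(d)}\sum_{f|(d,n)}f\mu(f).
\end{equation}
Assuming the Generalized Riemann Hypothesis (GRH), Goldston and
Y{\i}ld{\i}r{\i}m \cite{GY1} deduced from its pair correlations that
$\max(\Delta^+,\Delta^-)\gg(h\log N)^{1/2}$ for $h\le N^{1/3-\e}$. In
\cite[Theorem 3]{GY2} they used its triple correlations to separate the signs,
and proved under GRH that for fixed $\eta>0$
\begin{equation}\label{GY}
\Delta^{\pm}(N,h)>\Bigl(\frac{\sqrt{1-5\alpha}}{2}-\eta\Bigr)(h\log N)^{1/2}
\end{equation}
when $\log^{14}N\ll h\ll N^{1/7-\e}$. A proof of GRH has very recently been
announced by Alp\"oge; see Liu's written account \cite{L}. It would remove the
hypothesis from \eqref{GY}, but would change neither the range nor the size of
the bound. We improve both, and our first two theorems make no use of GRH.

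\begin{theorem}\label{T1}
Let $\e,\eta>0$ be fixed. For all sufficiently large $N$, the inequality
\eqref{GY} holds unconditionally, with both signs, for
$(\log N)^{1+\e}\le h\le N^{1/5-\e}$.
\end{theorem}

The constant in \eqref{GY} is less than $1/2$. Our main result replaces it by a
quantity which is unbounded as $\alpha\to0$.

\begin{theorem}\label{T2}
Let $\e,\eta>0$ be fixed. There is $\alpha_0=\alpha_0(\eta)>0$ such that, for
all sufficiently large $N$ and $(\log N)^{1+\e}\le h\le N^{\alpha_0}$, we have
with both signs
\begin{equation}\label{main}
\Delta^{\pm}(N,h)\ge(1-\eta)
\Bigl(h\log N\,\log\frac{\log N}{\log h}\Bigr)^{1/2}.
\end{equation}
\end{theorem}

For small $h$ we take \eqref{main} from \eqref{GS}; the new range begins at
$h=\exp((\log N)^{1/2-o(1)})$. For example, if $\log h\sim(\log N)^\tau$ with
$1/2\le\tau<1$, the bound is $((1-\tau-o(1))h\log N\log\log N)^{1/2}$. The two
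theorems combine to give

\begin{corollary}
For large $N$ and $(\log N)^{1+\e}\le h\le N^{1/5-\e}$ we have
\[
\Delta^{\pm}(N,h)\gg_\e\Bigl(h\log N\,\log\frac{\log N}{\log h}\Bigr)^{1/2}.
\]
In particular \eqref{goal} holds whenever $(\log N)^{1+\e}\le h\le N^{o(1)}$.
\end{corollary}

With the Riemann Hypothesis for $\zeta(s)$ alone, we can separate the signs in
the whole range of \cite{GY1}, at a small cost in size. Given \cite{L}, the next
theorem is also unconditional.

\begin{theorem}\label{T3}
Assume the Riemann Hypothesis. Fix $\e>0$ and a sign, let $N$ be sufficiently
large, and let $h\ge N^{1/6}$.

{\rm(i)} If $h\le N^{1/3-\e}$, then $\Delta^\pm(N,h)\ge h^{1/2-\e}$.

{\rm(ii)} If $h\le N^{1/4-\e}$, then $\Delta^\pm(N,h)\gg_\e h^{1/2}$. Moreover
there is an integer $H\in[h,h\log^3N]$ with
$\Delta^\pm(N,H)\gg_\e(H\log N)^{1/2}$.
\end{theorem}

We have not been able to prove \eqref{goal} for a fixed $\alpha>0$, nor to treat
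$\alpha>1/3$.

The argument of \cite{GY2} averages $\Delta_h(n)$ against the square of a linear
function of $\sum_{j\le h}\lambda_R(n+j)$. For Theorem \ref{T2} we cut the sum
\eqref{lambda} into ranges of $d$ and use the square of a polynomial of large
degree in all the pieces. This is in the spirit of Soundararajan's resonance
method \cite{So}. The piece of size $d$ is weighted by $1/\log d$, and the gain
comes from the divergence of $\int dt/t$, as in the Maynard--Tao sieve \cite{May}
and in the work of Bondarenko and Seip \cite{BS}. The moments we need are
analogues, of growing order, of those in \cite{MV} and \cite{MS}. In place of GRH
we use Heath-Brown's identity and the large sieve, as Bui and Heath-Brown
\cite{BH} did in another problem, together with an averaging which cancels the
zeros of $\zeta(s)$ with real part at least $5/6$. Such averagings are familiar
from the study of sign changes of trigonometric polynomials (cf.\ \cite{KO}).

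\bigskip

\textit{Notation.} The letter $p$ denotes a prime, $\omega(d)$ is the number of
prime factors of $d$, $e(\theta)=e^{2\pi i\theta}$, and $[\mathbf d]$ is the least
common multiple of the entries of $\mathbf d$. A star restricts a sum to
primitive characters or to reduced residues. We may and do suppose that $\e$ and
$\eta$ are less than $1/20$. Implied constants may depend on the fixed parameters
$\e,\eta,\delta$, but never on $h$ or $k$, and $o(1)$ refers to $N\to\infty$. We
put
\[
w=\lceil 3\log\log N\rceil,\qquad \LL=\exp\bigl((\log\log N)^2\bigr),\qquad
P_y=\prod_{p\le y}p,\qquad P=P_N .
\]

\section{Lemmas}

We begin with three known estimates for characters. By the prime number theorem
for $\psi(t,\chi)$ and Page's theorem \cite[Chapters 14 and 20]{D}, there is
$c_0>0$ such that
\begin{equation}\label{page}
\psi(t,\chi)\ll N\exp(-2c_0\sqrt{\log N})\qquad(N\le t\le2N)
\end{equation}
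for all primitive $\chi$ of conductor $1<r\le\exp(c_0\sqrt{\log N})$, with at most
one exception, whose conductor tends to infinity with $N$. If the exception exists
and has squarefree conductor, let $p_0$ be the largest prime factor of that
conductor. Otherwise let $p_0$ be a prime exceeding $N$. In either case
$p_0\to\infty$. Next, Vaughan's mean value theorem \cite[Chapter 28]{D} states
that for $R\le N$
\begin{equation}\label{vaughan}
\sum_{r\le R}\ \sumstar_{\chi\bmod r}\max_{t\le2N}|\psi(t,\chi)|
\ll(N+N^{5/6}R+N^{1/2}R^2)\log^4N .
\end{equation}
Finally (see \cite{CoS}), for $m\le N$ and $J\geq1$,
\begin{equation}\label{fourth}
\frac1{\phi(m)}\sum_{\substack{\chi\bmod m\\ \chi\ne\chi_0}}
\Bigl|\sum_{j\le J}\chi(j)\Bigr|^4\le J^2N^{o(1)} .
\end{equation}

For a function $F$ of period $P$, let $\E F$ be its mean value and
$\|F\|_k=(\E|F|^k)^{1/k}$. We write $F=\sum_{q|P}F_q$, where $F_q$ is a linear
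combination of the $e(an/q)$ with $(a,q)=1$. These components are orthogonal. We
say that $F$ has \emph{level} $Q$ if $F_q=0$ whenever $q>Q$ or $p_0|q$. If each
function $f_i$ consists of a single component, with denominator $d_i$, the
fundamental lemma of Montgomery and Vaughan \cite{MV} gives
\begin{equation}\label{MV}
\Bigl|\E\prod_if_i\Bigr|\le\frac1{[\mathbf d]}\prod_id_i^{1/2}\|f_i\|_2 .
\end{equation}
(Their lemma assumes that no prime divides exactly one $d_i$. If one does, the
left side is zero.)

For $d|P$ we have $\xi_d=\prod_{p|d}\xi_p=\mu(d)c_d/\phi(d)$, where $c_d$ is
Ramanujan's sum, and $\|\xi_d\|_2^2=1/\phi(d)$. Also $\xi_p(n)$ is $-1$ if $p|n$
and $1/(p-1)$ otherwise, so $\E\xi_p=0$ and $\E|\xi_p|=2/p$. If the integers $j_i$
occupy $m$ classes modulo $p$, then separating the $m$ classes $n\equiv-j_i$ from
the rest gives
\begin{equation}\label{local}
\Bigl|\E\prod_i\xi_p(n+j_i)\Bigr|\le\frac{m+1}{(p-1)^m}\le\Bigl(\frac4p\Bigr)^m .
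\end{equation}
Let $\Lambda_y=\sum_{d|P_y}\xi_d$. This equals $P_y/\phi(P_y)\ll\log y$ on the
integers coprime to $P_y$ and vanishes elsewhere. Our periodic model for
$\Delta_h$ is
\[
X(n)=\sum_{j=1}^h\Lambda_N(n+j)-h,
\]
whose components are $X_1=0$ and $X_d(n)=\sum_{j\le h}\xi_d(n+j)$ for $d>1$.
With $I(\theta)=\sum_{j\le h}e(j\theta)$, Parseval's identity gives
\begin{equation}\label{pars}
\sum_{a=1}^{d-1}|I(a/d)|^2\le d\min(h,d),\qquad\text{so that}\qquad
\|X_d\|_2^2\le\frac{d\min(h,d)}{\phi(d)^2}.
\end{equation}

We call $d$ \emph{admissible} if $1<d\le N$, $d$ is squarefree, $p_0\nmid d$ and
$\omega(d)\le w$. An admissible set is a set of such integers. For a set $\D$ of
divisors $d>1$ of $P$ we put
\[
\lambda_\D=\sum_{d\in\D}\xi_d,\qquad Y_\D=\sum_{d\in\D}X_d,\qquad
v(\D)=\sum_{d\in\D}\frac1{\phi(d)} .
\]
The divisors of $P$ with $\omega(d)>w$ contribute at most
$2^{-w}\prod_{p\le N}(1+2/(p-1))\ll1$ to any $v(\D)$. Since
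$\sum_{d\le z}\mu^2(d)/\phi(d)=\log z+O(1)$ and $p_0\to\infty$, the set $\D$ of
all admissible integers in $(z_1,z_2]\subset(1,N]$ satisfies
\begin{equation}\label{density}
v(\D)=(1+o(1))\log(z_2/z_1)+O(1).
\end{equation}

Fix a smooth function $W\ge0$ supported in $[1.1,1.5]$ with $\int W=1$.

\begin{lemma}\label{L1}
For every large $N$ there is $x\in[N,1.2N]$ such that
\[
\frac1x\sum_n\Lambda(n)W(n/x)=1+O(N^{-1/6}).
\]
\end{lemma}

We fix this $x$ and write
\[
\A f=\frac1x\sum_nf(n)W(n/x).
\]
Only $n\in[1.1N,1.8N]$ occur here. By Poisson summation, for every fixed $C$,
\begin{equation}\label{poisson}
\A1=1+O(N^{-C}),\qquad \A\,e(\theta n)\ll(1+N|\theta|)^{-C}\quad(|\theta|\le1/2).
\end{equation}

\begin{lemma}\label{L2}
Let $1\le R\le N^{1/2}$ and $U=\max(R,N^{2/5})$. Then
\[
\Bigl(\sum_{R<r\le2R}\ \sumstar_{\chi\bmod r}|\A(\Lambda\chi)|^{4/3}\Bigr)^{3/4}
\le N^{o(1)}\bigl(1+R^{1/2}UN^{-1/2}\bigr).
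\]
\end{lemma}

For a primitive character $\chi$ of conductor $r|P$ we define
\[
\langle G,\chi\rangle=\E(\Lambda_N G\overline\chi),\qquad\text{and we put}\qquad
F^\sharp(n)=\sum_{j=1}^hF(n-j).
\]
If $G$ has period $q|P$, then $\langle G,\chi\rangle$ vanishes unless $r|q$, in
which case it is the average of $G\overline\chi$ over the reduced residues
modulo $q$.

\begin{lemma}\label{L3}
Let $1\le k\le\log N$. The function $\Xi=\sum_{d|P,\ \omega(d)\le w}|\xi_d|$
satisfies $\|\Xi\|_k\le\LL^{O(1)}$. If $\D_1,\dots,\D_k$ are admissible, then
$F=h^{-k/2}\prod_iY_{\D_i}$ has level $\prod_i\max\D_i$, and
\begin{equation}\label{comp}
\|F_q\|_2\le\LL^{O(k)}q^{-1/2},\qquad
|\langle F^\sharp,\chi\rangle|\le\LL^{O(k)}h^{k/2+1}r^{-1}
\end{equation}
for all $q|P$ and all primitive $\chi$ of conductor $r|P$.
\end{lemma}

For $k=2$ we need to save a factor $h$ in the last bound, on average over $\chi$.

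\begin{lemma}\label{L4}
Let $\D\subset(1,N^{1/4}]$ be admissible and $F=Y_\D^2/h$. For $r|P$ with
$r>N^{1/4}$,
\[
\sumstar_{\chi\bmod r}|\langle F^\sharp,\chi\rangle|^4\le N^{o(1)}h^4r^{-3}.
\]
\end{lemma}

\section{Proofs of the lemmas}

\emph{Proof of Lemma \ref{L1}.} Let $n(T)$ count the zeros $\rho=\beta+i\gamma$ of
$\zeta(s)$ with $\beta\ge5/6$ and $0<\gamma\le T$. Platt and Trudgian \cite{PT}
showed that $n(T)=0$ for $T\le T_0=3\cdot10^{12}$. For $T\ge T_0$, Chourasiya and
Simoni\v c \cite[Corollary 1]{CS} give
\[
n(T)\le21.77\,T^{3/7}(\log T)^{17/7}+8.29\log^2T+147\log T .
\]
The ratio of the right side to $T^{5/6}$ is less than $0.7$ at $T_0$ and decreases
from there on. Hence, summing over these zeros,
\begin{equation}\label{zerosum}
\sum\frac\pi\gamma\le\pi\int_{T_0}^\infty T^{-7/6}\,dT
=6\pi T_0^{-1/6}<0.16<\log1.2 .
\end{equation}

Let $g(x)=x^{-1}\sum_n\Lambda(n)W(n/x)-1$. The Mellin transform $\widetilde W$
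decays rapidly on vertical lines, so for $N\le x\le1.2N$ the explicit formula
gives
\[
g(x)=-2\,\Re\sum_{\beta\ge5/6,\ 0<\gamma\le N}\widetilde W(\rho)x^{\rho-1}
+O(N^{-1/6}).
\]
For each zero in this finite sum, let $\nu_\rho$ be the probability measure with
masses at $0$ and $\pi/\gamma$ in the ratio $1:e^{\pi(1-\beta)/\gamma}$. Then
$\int e^{(\rho-1)u}d\nu_\rho(u)=0$. The convolution $\nu$ of all the $\nu_\rho$
(the unit mass at $0$ if there are none) is supported in $[0,\log1.2]$ by
\eqref{zerosum}, and it annihilates every term of the sum. Thus
$\int g(Ne^u)\,d\nu(u)\ll N^{-1/6}$. Since $g$ is real and continuous, it takes
this average value at some point of $[N,1.2N]$.

\medskip

\emph{Proof of Lemma \ref{L2}.} In this proof $\|\cdot\|_s$ is the $\ell^s$ norm
over the $O(R^2)$ characters in question. Let $\mu'$ be the restriction of $\mu$
to $[1,(2N)^{1/3}]$. Heath-Brown's identity \cite{HB} says that on $[1,2N]$
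\[
\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,(\mu')^{*j}*1^{*(j-1)}*\log .
\]
We split the variables dyadically and separate them by Mellin inversion of $W$. It
then suffices to prove, for real $t$, that
\begin{equation}\label{prodS}
\Bigl\|\prod_iS_i\Bigr\|_{4/3}\le(1+|t|)^2N^{o(1)}\bigl(N+N^{1/2}R^{1/2}U\bigr).
\end{equation}
Here there are at most six factors
$S_i=\sum_{M_i/2<n\le M_i}a_i(n)\chi(n)n^{-it}$, with $M_i\ge1$,
$\prod M_i\asymp N$ and $a_i\in\{\mu',1,\log\}$. If $S$ is a subproduct, of length
$M=\prod M_i$, the large sieve applied to $S$ and to $S^2$ gives
\begin{equation}\label{LS}
\|S\|_2\le N^{o(1)}(R+M^{1/2})M^{1/2},\qquad
\|S\|_4\le N^{o(1)}(R^{1/2}+M^{1/2})M^{1/2}.
\end{equation}

Put $V=N/U^2$, so that $1\le V\le U^{1/2}$. Suppose first that some subproduct,
possibly empty, has length $M\in[V,U]$. We apply H\"older's inequality with the
$\ell^4$ norm on this subproduct and the $\ell^2$ norm on its complement. Since
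$M\le U$, $N/M\le U^2$ and $R\le U$, the result is
\[
N^{1/2+o(1)}\bigl(R^{1/2}+M^{1/2}\bigr)\bigl(R+(N/M)^{1/2}\bigr)
\le N^{1/2+o(1)}\bigl(R^{1/2}U+N^{1/2}\bigr).
\]

Otherwise each $M_i$ is less than $V$ or greater than $U$. Let $S$ be the product
of the factors of the first kind. Multiplying them in one at a time and using
$V^2\le U$, we see that $S$ has length less than $V$. Hence
\[
\|S\|_{4/3}\ll R^{1/2}\|S\|_2\le N^{o(1)}R^{1/2}UV^{1/2}=N^{1/2+o(1)}R^{1/2}.
\]
As $U\ge N^{2/5}$, there are at most two factors of the second kind, and their
coefficients are $1$ or $\log$. Each is $\ll(1+|t|)R^{1/2}\log^2N$ by the
P\'olya--Vinogradov inequality and partial summation. This proves \eqref{prodS}.

\medskip

\emph{Proof of Lemma \ref{L3}.} Let $\mathbf d$ run over the $k$-tuples of divisors
of $P$ with every $\omega(d_i)\le w$. Then $\omega([\mathbf d])\le kw$, and at most
$(kw+1)^{kw}\le\LL^{O(k)}$ tuples have a given least common multiple. Therefore
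\begin{equation}\label{count}
\sum_{\mathbf d:\ q|[\mathbf d]}\frac{4^{kw}}{[\mathbf d]}
\le\LL^{O(k)}\sum_{q|m|P}\frac1m\le\frac{\LL^{O(k)}}q .
\end{equation}
Since $|\xi_p|\le1$, $\E|\xi_p|=2/p$ and $0\le1+\xi_p\le2$, both
$\E\prod_i|\xi_{d_i}(n+j_i)|$ and $\E\bigl(\Lambda_N(n)\prod_i|\xi_{d_i}(n+j_i)|\bigr)$
are at most $4^{kw}/[\mathbf d]$, for any shifts $j_i$. Taking $q=1$ in
\eqref{count} gives $\E\,\Xi^k\le\LL^{O(k)}$. Taking $q=r$ and summing over the
$h^{k+1}$ choices of shifts gives the second bound of \eqref{comp}.

The component $G=(\prod_iX_{d_i})_q$ vanishes unless $q|[\mathbf d]$, which gives
the level. If $q|[\mathbf d]$, then \eqref{MV} and \eqref{pars} yield
\[
\|G\|_2^2=\E\Bigl(\overline G\prod_iX_{d_i}\Bigr)
\le\frac{q^{1/2}\|G\|_2}{[\mathbf d]}\,h^{k/2}\prod_i\frac{d_i}{\phi(d_i)} .
\]
The last product is at most $2^{kw}$, so \eqref{count} gives the first bound of
\eqref{comp}.

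\medskip

\emph{Proof of Lemma \ref{L4}.} By \eqref{lambda} we have
$\lambda_\D(n)=\sum_{f|n}b_f$, where $b_f\ll\log^2N$ is supported on squarefree
$f\le N^{1/4}$. Thus $F^\sharp$ is the average, over the $h$ intervals
$J=[1-j_0,h-j_0]$ with $1\le j_0\le h$, of
\[
\sum_{f_1,f_2}b_{f_1}b_{f_2}G_{f_1,f_2}(n),\qquad
G_{f_1,f_2}(n)=\prod_{i=1}^2\#\{j\in J:\ f_i|n+j\}.
\]
Fix $J,f_1,f_2$ with $r|q=[f_1,f_2]$, and let $g=(f_1,f_2)$. Write $r=r_1r_2r_3$
with $r_1|f_1/g$, $r_2|f_2/g$, $r_3|g$, and correspondingly
$\chi=\chi_1\chi_2\chi_3$. Since $r$ exceeds $f_1$ and $f_2$, we have $r_1,r_2>1$.
Put $T_i(\chi')=\sum_{j\in J,\ (j,f_i)=1}\overline{\chi'}(j)$. The congruences
$n\equiv-j_i\pmod{f_i}$ are compatible when $j_1\equiv j_2\pmod g$. Detecting this
condition with characters, we find
\[
\langle G_{f_1,f_2},\chi\rangle=\frac{\chi(-1)}{\phi(q)\phi(g)}
\sum_{\chi'\bmod g}T_1(\chi'\chi_3\chi_1)\,T_2(\overline{\chi'}\chi_2).
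\]
By H\"older's inequality,
\[
|\langle G_{f_1,f_2},\chi\rangle|^4\le\frac1{\phi(q)^4}\prod_{i=1}^2
\Bigl(\frac1{\phi(g)}\sum_{\chi'\bmod g}|T_i(\chi'\chi_i)|^4\Bigr).
\]
The $\chi'\chi_i$ are distinct nonprincipal characters modulo $gr_i$. We split $J$
at $0$, remove the condition $(j,f_i/gr_i)=1$ by M\"obius inversion, and apply
\eqref{fourth}. This shows that the $i$th factor, summed over $\chi_i$, is at most
$r_ih^2N^{o(1)}$. Hence
\[
\Bigl(\ \sumstar_{\chi\bmod r}|\langle G_{f_1,f_2},\chi\rangle|^4\Bigr)^{1/4}
\le N^{o(1)}\frac{r^{1/4}h}q .
\]
The sum of $1/q$ over the pairs $f_1,f_2$ with $r|q$ is at most $N^{o(1)}/r$, and
Minkowski's inequality finishes the proof.

\section{Mixed correlations with a periodic weight}

We now show that $\Delta_h$ may be replaced by $X$ in averages against suitable
weights. It is essential that the errors be small compared with $h^{1/2}$, and not
merely with $h$.

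\begin{proposition}\label{P1}
Let $h\le N^{1/3-\e}$, and let $F$ have level $Q\le N^{1/2}$, with
$\|F_q\|_2\le Mq^{-1/2}$ for all $q$. Then $\A F=\E F+O(M/N)$ and
\[
\A(\Delta_hF)=\E(XF)+O\bigl(Mh^{1/2}\exp(-\tfrac13c_0\sqrt{\log N})\bigr)
+\mathcal T .
\]
Here $\mathcal T=0$ if $Q\le N^{1/3-\e}$. In general, if
\begin{equation}\label{hyp}
\sumstar_{\chi\bmod r}|\langle F^\sharp,\chi\rangle|^4\le B^4r^{-3}
\qquad(r|P,\ r>N^{1/4}),
\end{equation}
then $|\mathcal T|\le BN^{o(1)}(N^{-1/10}+QN^{-1/2})$.
\end{proposition}

\begin{proof}
The Fourier coefficients of $F_q$ have absolute sum at most
$q^{1/2}\|F_q\|_2\le M$. Hence $|F_q|\le M$ and $|F|\le MQ$, and the formula for
$\A F$ follows from \eqref{poisson}. Since $W((n-j)/x)=W(n/x)+O(h/N)$ for $j\le h$,
\begin{equation}\label{shift}
\A(\Delta_hF)=\A(\Lambda F^\sharp)-h\E F+O(Mh^2Q/N),
\end{equation}
and this error is $O(Mh^{1/2}N^{-\e})$.

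For $(n,q)=1$ we have
\[
F_q^\sharp(n)=\sum_{r|q}\ \sumstar_{\chi\bmod r}\langle F_q^\sharp,\chi\rangle\chi(n).
\]
For every $n$, both sides are at most $q^{1/2}\|F_q^\sharp\|_2\le hM$ in absolute
value, by Cauchy's inequality and Parseval's identity. The sum of $\Lambda(n)$ over
$n\le2N$ with $(n,q)>1$ is $O(\log^2N)$. Summing over $q$, we obtain
\begin{equation}\label{chars}
\A(\Lambda F^\sharp)=\sum_{\substack{r\le Q\\ r|P,\ p_0\nmid r}}\
\sumstar_{\chi\bmod r}\langle F^\sharp,\chi\rangle\,\A(\Lambda\chi)
+O\Bigl(\frac{MhQ\log^2N}N\Bigr),
\end{equation}
again with an acceptable error.

If $r|q$ and $(a,q)=1$, the evaluation of Gauss sums gives
$|\langle e(an/q),\chi\rangle|=r^{1/2}/\phi(q)$. Passing from $F$ to $F^\sharp$
multiplies the coefficient of $e(an/q)$ by $I(-a/q)$. For $q>1$, Cauchy's
inequality and \eqref{pars} therefore give
\[
|\langle F_q^\sharp,\chi\rangle|\le\frac{r^{1/2}}{\phi(q)}\|F_q\|_2(qh)^{1/2}
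\le\frac{M(rh)^{1/2}}{\phi(q)} .
\]
Summing over the multiples $q$ of $r$, we get
\begin{equation}\label{point}
\langle F^\sharp,\chi\rangle\ll M(h/r)^{1/2}\log^2N\qquad(r>1),
\end{equation}
and also $\langle F^\sharp,1\rangle\ll Mh\log^2N$. Now
$\langle F^\sharp,1\rangle=\E(XF)+h\E F$. By Lemma \ref{L1}, the term $r=1$ of
\eqref{chars} differs from this by
$O(MhN^{-1/6}\log^2N)=O(Mh^{1/2}N^{-\e/3})$.

The exceptional character does not occur in \eqref{chars}. Put
$R_1=\exp(c_0\sqrt{\log N})$. By \eqref{page} and \eqref{point}, the conductors
$1<r\le R_1$ contribute $O(Mh^{1/2}R_1^{-1/2}\log^2N)$. By \eqref{vaughan} and
\eqref{point}, the conductors $R<r\le2R$ contribute
\[
\ll Mh^{1/2}\bigl(R^{-1/2}+N^{-1/6}R^{1/2}+N^{-1/2}R^{3/2}\bigr)\log^6N .
\]
This is acceptable after summation over dyadic $R\in[R_1,N^{1/3-\e}]$.

Let $\mathcal T$ be the contribution of $r>N^{1/3-\e}$. By H\"older's inequality,
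\eqref{hyp} and Lemma \ref{L2}, each dyadic block of $\mathcal T$ is at most
\[
BR^{-1/2}N^{o(1)}\bigl(1+R^{1/2}N^{-1/2}\max(R,N^{2/5})\bigr)
\]
in absolute value. Since $N^{1/4}<R\le Q$, this gives the stated bound.
\end{proof}

\section{The third mixed moment and the proof of Theorem \ref{T1}}

Theorem \ref{T2}, whose proof does not depend on this section, contains
\eqref{GY} when $\alpha$ is below a certain positive constant. So we suppose here
that $\alpha\gg1$. Fix $\delta>0$ small in terms of $\e$ and $\eta$. Let $\D$
consist of the admissible integers with
\[
h^{1+\delta}<d\le D=(N/h)^{1/4}N^{-\delta},
\]
and write $Y=Y_\D$, $v=v(\D)$. By \eqref{density},
\begin{equation}\label{v}
v\ge\bigl(\tfrac14(1-5\alpha)-2\delta\bigr)\log N .
\end{equation}
Since $|c_d(j)|\le(d,j)$, we have
\[
\|X_d\|_2^2=\frac1{\phi(d)^2}\sum_{|j|<h}(h-|j|)c_d(j)
=\frac h{\phi(d)}+O\Bigl(\frac{h^22^{\omega(d)}}{\phi(d)^2}\Bigr).
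\]
By orthogonality it follows that
\begin{equation}\label{second}
\E Y^2=\E(XY)=hv+O(h^{1-\delta}N^{o(1)}).
\end{equation}

We next show that
\begin{equation}\label{third}
|\E(XY^2)|\le h^{(3-\delta)/2}N^{o(1)} .
\end{equation}
Put $H_0=h^{1-\delta}$ and $H_1=H_2=h^{1+\delta}$. By \eqref{pars} and
\eqref{comp}, the components $X_d$ of $X$ with $d\le H_0$ contribute at most
\[
\sum_{d\le H_0}\|X_d\|_2\|(Y^2)_d\|_2\le hH_0^{1/2}N^{o(1)} .
\]
The other components contribute at most $\sum_{\mathbf j}T(\mathbf j)$, where
$\mathbf j=(j_0,j_1,j_2)\in[1,h]^3$ and
\[
T(\mathbf j)=\sum_{d_i|P,\ d_i>H_i}\Bigl|\E\prod_{i=0}^2\xi_{d_i}(n+j_i)\Bigr| .
\]
A term vanishes if some prime divides exactly one $d_i$. For any $\theta_i\ge0$,
Rankin's method and \eqref{local} give
\[
T(\mathbf j)\le\prod_{i=0}^2H_i^{-\theta_i}\prod_{p\le N}
\Bigl(1+\sum_{\substack{S\subset\{0,1,2\}\\|S|\ge2}}
(4/p)^{m_p(S)}\prod_{i\in S}p^{\theta_i}\Bigr),
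\]
where $m_p(S)$ is the number of classes modulo $p$ occupied by the $j_i$ with
$i\in S$. There are three cases.

If the $j_i$ are all equal, we take all $\theta_i=0$. The product over $p$ is
$N^{o(1)}$, and these triples contribute $hN^{o(1)}$.

If exactly two are equal, we take $\theta_i=1$ for the remaining index and
$\theta_i=0$ for those two. The factor at $p$ is $O(1)$ if $p$ divides the nonzero
difference, and $1+O(1/p)$ otherwise. These triples contribute
$h^2H_0^{-1}N^{o(1)}=h^{1+\delta}N^{o(1)}$.

If the $j_i$ are distinct, we take all $\theta_i=1/2$. The factor at $p$ is
$1+O(1/p)$, $O(1)$ or $O(p^{1/2})$ according as the $j_i$ occupy three, two or one
classes. Thus
\[
T(\mathbf j)\le N^{o(1)}h^{-(3+\delta)/2}(j_0-j_1,j_0-j_2)^{1/2}.
\]
Since $\sum_{a,b\le h}(a,b)^{1/2}\ll h^2$, these triples contribute
$h^{(3-\delta)/2}N^{o(1)}$. This proves \eqref{third}.

Now take $F=(v^{1/2}\pm h^{-1/2}Y)^2$, a weight of the type used in \cite{GY2}.
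From \eqref{second}, \eqref{third} and $\E X=\E Y=0$ we get
\[
\E F=2v+o(1),\qquad \pm\E(XF)=2v^{3/2}h^{1/2}+o(h^{1/2}).
\]
By Lemma \ref{L3}, Proposition \ref{P1} applies with $Q=D^2$ and $M=\LL^{O(1)}$.
Only the term $Y^2/h$ of $F$ contributes to \eqref{hyp}, so Lemma \ref{L4} allows
$B=hN^{o(1)}$. Then
\[
|\mathcal T|\le h^{1/2}N^{o(1)}\bigl(h^{1/2}N^{-1/10}+N^{-2\delta}\bigr)
=o(h^{1/2}).
\]
As $F\ge0$, we conclude that
\[
\Delta^\pm(N,h)\ge\frac{\pm\A(\Delta_hF)}{\A F}=(1+o(1))(hv)^{1/2}.
\]
Theorem \ref{T1} follows from \eqref{v}.

\section{Mixed moments of growing order}

Higher moments become manageable when every $d$ has a prime factor somewhat larger
than $h$, because such a prime forces the shifts $j$ to coincide in pairs.

\begin{proposition}\label{P2}
Fix $0<\delta\le1/2$, and let $y=h^{1+\delta}\le N$ and $1\le k\le\sqrt{\log N}$.
Let $\D_1,\dots,\D_k$ be admissible sets, every element of which has a prime factor
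greater than $y$. Let $\D_0$ be the set of all divisors of $P$ with such a factor.
Write $Y_i=Y_{\D_i}$, and for a set $\mathcal I$ of indices put
\[
\mathcal G(\mathcal I)=\sum_\pi\prod_{\{i,i'\}\in\pi}v(\D_i\cap\D_{i'}),
\]
where $\pi$ runs over the partitions of $\mathcal I$ into pairs. Then
\begin{align}
h^{-k/2}\,\E(Y_1\cdots Y_k)&=\mathcal G(\{1,\dots,k\})
+O(\LL^{O(k)}h^{-\delta/2}),\label{wick1}\\
h^{-(k+1)/2}\,\E(XY_1\cdots Y_k)&=\mathcal G(\{0,\dots,k\})
+O(\LL^{O(k)}h^{-\delta/2}).\label{wick2}
\end{align}
\end{proposition}

\begin{proof}
Let $\E'$ denote the average over $n$ modulo $P/P_y$, with $n$ modulo $P_y$ held
fixed. Let $\mathcal I$ be either of the two index sets above, and
$K=|\mathcal I|$. We shall prove that
\begin{equation}\label{cond}
\Bigl\|h^{-K/2}\,\E'\prod_{i\in\mathcal I}Y_i-\mathcal G(\mathcal I)\Bigr\|_2
\le\LL^{O(k)}h^{-\delta/2}.
\end{equation}
This gives \eqref{wick1}, and it gives \eqref{wick2} with $Y_0$ in place of $X$.
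The difference $X-Y_0=\sum_{d|P_y}X_d$ has period $P_y$ and mean zero, and
$\|X-Y_0\|_2\ll h^{1/2}\log N$ by \eqref{pars}. So \eqref{cond} for
$\{1,\dots,k\}$ and Cauchy's inequality show that $X-Y_0$ contributes only to the
error term of \eqref{wick2}.

To prove \eqref{cond}, write $\lambda_i=\lambda_{\D_i}$ and
\[
\prod_{i\in\mathcal I}Y_i=\sum_{\mathbf j\in[1,h]^{\mathcal I}}\Pi_{\mathbf j},
\qquad \Pi_{\mathbf j}(n)=\prod_{i\in\mathcal I}\lambda_i(n+j_i).
\]
We have $|\lambda_i|\le\Xi$ for $i\ge1$, and
$\lambda_0=\Lambda_N-\Lambda_y\ll\log N$. By Lemma \ref{L3} and H\"older's
inequality, $\|\Pi_{\mathbf j}\|_2\le\LL^{O(k)}$. Call an index $i$
\emph{single} if $j_i$ differs from all the other entries of $\mathbf j$.

Suppose first that $\mathbf j$ has $s\ge1$ single indices. Separating the large
prime factors of each $d$, we write $\lambda_i=\sum_f\xi_f\nu_{i,f}$, where $f>1$
runs over the divisors of $P/P_y$ and $\nu_{i,f}$ has period $P_y$. Here
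$\nu_{0,f}=\Lambda_y$. For $i\ge1$ we have $|\nu_{i,f}|\le\Xi$, and only $f$ with
$\omega(f)\le w$ occur. Hence
\begin{equation}\label{large}
\|\E'\Pi_{\mathbf j}\|_2\le\LL^{O(k)}\sum_{\mathbf f}
\Bigl|\E\prod_{i\in\mathcal I}\xi_{f_i}(n+j_i)\Bigr|,
\end{equation}
where $\omega(f_i)\le w$ for $i\geq 1$. In a nonzero term, each prime factor of
$q=[\mathbf f]$ divides at least two of the $f_i$. Thus $\omega(q)\le kw$, and each
$q$ arises from at most $2^{kw}(kw+1)^{kw}\le\LL^{O(k)}$ tuples.

For $p|q$, consider the indices $i$ with $p|f_i$. Suppose that $s_p$ of them are
single, and that their shifts $j_i$ take $m_p$ different values. These values are
distinct modulo $p$, since $p>h$. We have $m_p\ge\max(1,s_p)$, and $m_p\ge2$ if
$s_p=1$. So in all cases $m_p\ge1+s_p/2$. Also $\sum_pm_p\le2kw$. By
\eqref{local}, the term in \eqref{large} is at most
\[
\frac{4^{2kw}}q\prod_{i\ \mathrm{single}}f_i^{-1/2}\le\frac{4^{2kw}}q\,y^{-s/2}.
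\]
Summing over $q|P$ gives $\|\E'\Pi_{\mathbf j}\|_2\le\LL^{O(k)}y^{-s/2}$. At most
$K^Kh^{(K+s)/2}$ tuples $\mathbf j$ have $s$ single indices. Since
$(h/y)^{s/2}\le h^{-\delta/2}$, all the tuples with $s\ge1$ make an acceptable
contribution to \eqref{cond}.

Now consider the tuples with no single index. One with $K/2$ different entries is
constant on the pairs of exactly one $\pi$. There are at most $K^Kh^{(K-1)/2}$
others, and at most $K^K$ pairings. So, apart from an error of norm at most
$\LL^{O(k)}h^{(K-1)/2}$, the sum of $\Pi_{\mathbf j}$ over these tuples is
\[
h^{K/2}\sum_\pi\prod_{\{i,i'\}\in\pi}G_{ii'},\qquad
G_{ii'}(n)=\frac1h\sum_{j=1}^h\lambda_i(n+j)\lambda_{i'}(n+j).
\]
By orthogonality $\E G_{ii'}=v(\D_i\cap\D_{i'})$. Let $G'=G_{ii'}-\E G_{ii'}$. The
function $\lambda_i\lambda_{i'}$ depends only on $(n,P)$, so it is a linear
combination of the $\xi_d$ with $d|P$. By \eqref{pars},
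$\|X_d\|_2^2\ll h\log N\,\|\xi_d\|_2^2$. It follows that
\[
\|G'\|_2\ll h^{-1/2}(\log N)^{1/2}\|\lambda_i\lambda_{i'}\|_2\le\LL^{O(1)}h^{-1/2}.
\]
Lemma \ref{L3} gives $\|G_{ii'}\|_{6K}\le\LL^{O(1)}$, and hence
$\|G'\|_3\le\|G'\|_2^{1/2}\|G'\|_6^{1/2}\le\LL^{O(1)}h^{-1/4}$. We replace the
factors $G_{ii'}$ by their means one at a time, using the $L^3$ norm for $G'$ and
the $L^6$ norm for the product of the other factors. The total error has $L^2$ norm
at most $\LL^{O(k)}h^{K/2-1/4}$. Since $\E'$ does not increase $L^2$ norms,
\eqref{cond} follows.
\end{proof}

\section{Completion of the proof of Theorem \ref{T2}}

It is enough to prove \eqref{main} with $1-O(\eta)$ in place of $1-\eta$, the
implied constant being absolute.

Suppose first that $\log h\le(\log N)^{1/2-\eta/8}$. The right side of \eqref{GS}
is $\gg h$ if $s\le20/\eta$, and is at least $h^{1/2+\eta/10}\ge h^{1/2}\log^2N$
otherwise. The interval $(x,x+h]$ contains at most one $m$th power for each
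$m\ge2$, so replacing $\vartheta$ by $\psi$ costs $O(\log N\log\log N)$. Taking
$n=\lfloor x\rfloor$, we obtain \eqref{main}.

From now on $\log h>(\log N)^{1/2-\eta/8}$, and $u=\log N/\log h$ is large in terms
of $\eta$. Put
\[
T=(\tfrac14-\eta)\log N,\qquad t_i=(1+\eta)^iu^\eta\log h\quad(0\le i\le m),
\]
where $m$ is the largest integer with $t_m\le\eta^3T$. Thus
$m\log(1+\eta)=(1-\eta)\log u+O_\eta(1)$. For $1\le i\le m$, let $\D_i$ consist of
the admissible $d$ with $t_{i-1}<\log d\le t_i$ which have a prime factor greater
than $y=h^{3/2}$. Write $Y_i=Y_{\D_i}$ and $v_i=v(\D_i)$. The last condition lowers
$v_i$ by at most $\sum_{d|P_y}1/\phi(d)\ll\log h$, whereas
$t_i-t_{i-1}\ge\eta u^\eta\log h$. So \eqref{density} gives
$v_i\ge(1-\eta)(t_i-t_{i-1})\ge1$, and therefore
\begin{equation}\label{S}
S:=\sum_{i=1}^m\frac{v_i}{t_i}\ge(1-O(\eta))\log u .
\end{equation}

Let $\kappa=((1-2\eta)T/S)^{1/2}$ and $a_i=\kappa v_i^{1/2}/t_i$. Let
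$\mathrm{He}_n$ be the monic Hermite polynomials for the standard normal
distribution, and define
\[
\RR_T(z_1,\dots,z_m)=\sum_{\substack{n_1,\dots,n_m\ge0\\ \sum n_it_i\le T}}\
\prod_{i=1}^m\frac{a_i^{n_i}}{n_i!}\mathrm{He}_{n_i}(z_i).
\]
We define $\RR_{T'}$ for $T'\le T$ in the same way, with the same $a_i$. Our weight
is
\[
F=\RR_T\Bigl(\pm\frac{Y_1}{\sqrt{hv_1}},\dots,\pm\frac{Y_m}{\sqrt{hv_m}}\Bigr)^2 .
\]

We first calculate with independent standard normal variables
$Z=(Z_1,\dots,Z_m)$, writing $\mathbf E$ for expectation. Let
$\mathcal N=\sum t_i\mathcal N_i$, where the $\mathcal N_i$ are independent Poisson
variables with means $a_i^2$. The $\mathrm{He}_n$ are orthogonal with
$\mathbf E\,\mathrm{He}_n^2=n!$, so for $T'\le T$
\[
\mathbf E\bigl(\RR_T(Z)\RR_{T'}(Z)\bigr)
=\exp\Bigl(\sum a_i^2\Bigr)\Pr(\mathcal N\le T').
\]
The mean of $\mathcal N$ is $\kappa^2S=(1-2\eta)T$, and its variance is
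$\sum a_i^2t_i^2\le t_mT\le\eta^3T^2$. By Chebyshev's inequality,
$\Pr(\mathcal N\le T-t_i)\ge1-\eta$ for every $i$. Put
$\Gamma=\mathbf E\,\RR_T(Z)^2\ge1$. Since $\mathrm{He}_n'=n\,\mathrm{He}_{n-1}$, we
have $\partial\RR_T/\partial z_i=a_i\RR_{T-t_i}$. Integration by parts now gives
\[
\mathbf E(Z_i\RR_T^2)=2a_i\,\mathbf E(\RR_T\RR_{T-t_i})\ge2(1-\eta)a_i\Gamma .
\]
With $Z_0=\sum v_i^{1/2}Z_i$, it follows from \eqref{S} that
\begin{equation}\label{gauss}
\mathbf E(Z_0\RR_T^2)\ge2(1-\eta)\kappa S\,\Gamma
\ge(1-O(\eta))(\log N\log u)^{1/2}\,\Gamma .
\end{equation}

We now pass to the integers. The degree of $\RR_T$ is at most
\[
k=\lfloor T/t_0\rfloor\le u^{1-\eta}\le(\log N)^{1/2-3\eta/8}.
\]
Consequently
\begin{equation}\label{small}
\LL^{O(k)}\bigl(h^{-1/4}+\exp(-\tfrac13c_0\sqrt{\log N})\bigr)=o(1).
\end{equation}
We have $\sum a_i^2\le T/t_0\le\log N$ and $m\le\log N$, so $\sum a_i\le\log N$. The
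coefficients of $\mathrm{He}_n$ have absolute sum at most $n!$, and $v_i\ge1$. Hence
$F$ is a polynomial of degree at most $2k$ in the $h^{-1/2}Y_i$, whose coefficients
have absolute sum at most $(1+\log N)^{2k}\le\LL^{O(k)}$.

Apply Proposition \ref{P2} with $\delta=1/2$ to each nonconstant monomial. The sets
$\D_1,\dots,\D_m$ are disjoint, so by Wick's formula the sums $\mathcal G$ are
exactly the corresponding moments of $Z_0$ and the $v_i^{1/2}Z_i$. In view of
\eqref{small} and the symmetry $Z\mapsto-Z$,
\begin{equation}\label{model}
\E F=\Gamma+o(1),\qquad \pm h^{-1/2}\,\E(XF)=\mathbf E(Z_0\RR_T^2)+o(1).
\end{equation}

By Lemma \ref{L3}, Proposition \ref{P1} applies to $F$ with
\[
Q=e^{2T}=N^{1/2-2\eta},\qquad M=\LL^{O(k)},\qquad B=\LL^{O(k)}h^{k+1}.
\]
Since $(k+1)\log h\le(u^{-\eta}+u^{-1})\log N$, we have $B\le N^\eta$ for large $u$.
Thus $\mathcal T=o(1)$. By \eqref{small}, the formulas \eqref{model} remain true
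with $\A F$ and $\A(\Delta_hF)$ in place of $\E F$ and $\E(XF)$. As $F\ge0$,
\eqref{gauss} gives
\[
\Delta^\pm(N,h)\ge\frac{\pm\A(\Delta_hF)}{\A F}
\ge(1-O(\eta))(h\log N\log u)^{1/2},
\]
which is Theorem \ref{T2}.

\section{Longer intervals: the proof of Theorem \ref{T3}}

For $h>N^{1/5}$ the square of a divisor sum has too high a level for Proposition
\ref{P1}. We use a linear weight instead, and bound from below
\begin{equation}\label{holder}
\sigma:=\bigl(\A|\Delta_h|^{4/3}\bigr)^{3/4}
\ge\frac{|\A(\Delta_hF)|}{(\A|F|^4)^{1/4}} .
\end{equation}
The Riemann Hypothesis enters only through the estimate of Saffari and Vaughan
\cite{SV},
\begin{equation}\label{SV}
\sum_{N\le n<2N}\Delta_H(n)^2\ll NH\log^2N\qquad(1\le H\le N).
\end{equation}
By H\"older's inequality $\sigma^2\le\A|\Delta_h|\,(\A\Delta_h^2)^{1/2}$, so
\eqref{SV} gives $\A|\Delta_h|\gg\sigma^2/(h^{1/2}\log N)$. By \eqref{shift} with
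$F=1$ and Lemma \ref{L1}, $\A\Delta_h\ll hN^{-1/6}\le h^{1/2}N^{-\e/2}$. Hence, for
some absolute $c>0$,
\begin{equation}\label{signs}
\A\max(\pm\Delta_h,0)=\tfrac12\bigl(\A|\Delta_h|\pm\A\Delta_h\bigr)
\ge\frac{c\,\sigma^2}{h^{1/2}\log N}-O(h^{1/2}N^{-\e/2}).
\end{equation}

For part (i), let $q$ run over the $\gg h$ squarefree integers in $(2h,4h]$ not
divisible by $p_0$. For these $q$,
\[
|\E(X(n)e(n/q))|=|I(1/q)|/\phi(q)\gg1 .
\]
So there are $b_q$ of modulus one such that $F(n)=h^{-1/2}\sum_qb_qe(n/q)$ has
$\E(XF)\gg h^{1/2}$. Proposition \ref{P1}, with $M=2$, $Q=4h$ and $\e/2$ in place of
$\e$, gives $|\A(\Delta_hF)|\gg h^{1/2}$. Since $h^3\le N^{1-3\e}$, \eqref{poisson}
gives
\[
\A|F|^4\ll1+h^{-2}\,\#\Bigl\{q_i\in(2h,4h]:\
\Bigl|\frac1{q_1}+\frac1{q_2}-\frac1{q_3}-\frac1{q_4}\Bigr|\le h^{-3}\Bigr\}.
\]
Robert and Sargos \cite[Theorem 2]{RS} proved that, for fixed real $a\ne0,1$, the
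inequality $|q_1^a+q_2^a-q_3^a-q_4^a|\le\theta L^a$ has at most
$L^{o(1)}(L^2+\theta L^4)$ solutions in integers $q_i\in(L,2L]$. With $a=-1$,
$L=2h$ and $\theta=2h^{-2}$ we get $\A|F|^4\le N^{o(1)}$. Thus
$\sigma\ge h^{1/2}N^{-o(1)}$, and (i) follows from \eqref{signs}.

For part (ii), let $\D$ consist of the admissible $d\le h^{1+3\e}$ with a prime
factor greater than $h^{1+\e}$. Counting only $d=pm$ with
$h^{1+\e}<p\le h^{1+2\e}$ and $m\le h^\e$, we see as in \eqref{density} that
$v=v(\D)\gg\log N$. Let $F=h^{-1/2}Y_\D$. Lemma \ref{L3} and Propositions \ref{P1}
and \ref{P2} give $\A(\Delta_hF)\sim h^{1/2}v$. The function $F^4$ has level
$N^{1-\e}$, so by \eqref{comp}, \eqref{poisson} and \eqref{wick1},
\[
\A F^4=\E F^4+o(1)=3v^2+o(1).
\]
Therefore \eqref{holder} gives
\begin{equation}\label{sigma}
\sigma\gg(h\log N)^{1/2},
\end{equation}
and \eqref{signs} yields $\Delta^\pm(N,h)\gg h^{1/2}$.

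It remains to recover the factor $(\log N)^{1/2}$. Let $m$ be the largest integer
with $2^m\le\log^3N$, and put
\[
H_i=2^ih,\qquad K=\max_{0\le i\le m}\frac{\Delta^\pm(N,H_i)}{H_i^{1/2}}>0 .
\]
The functions $G_i=KH_i^{1/2}\mp\Delta_{H_i}$ are nonnegative on $[N,2N]$, and for
$i<m$
\begin{equation}\label{add}
G_i(n)+G_i(n+H_i)=G_{i+1}(n)+(2-\sqrt2)KH_i^{1/2}.
\end{equation}
Let $J_i=[1.1N-H_i,\,1.8N]$ and
\[
z_i=H_i^{-1/2}\Bigl(\frac1N\sum_{n\in J_i}G_i(n)^{4/3}\Bigr)^{3/4}.
\]
Both $J_i$ and $J_i-H_i$ lie in $J_{i+1}$. We take the $\ell^{4/3}$ norm of
\eqref{add} over $J_{i+1}$. On the left we use $(a+b)^{4/3}\ge a^{4/3}+b^{4/3}$ for
$a,b\ge0$, and on the right Minkowski's inequality. This gives
$2^{3/4}z_i\le2^{1/2}z_{i+1}+K$, and so
\[
z_i\le2^{-1/4}z_{i+1}+K .
\]
By \eqref{SV}, $z_m\ll K+\log N$. Iterating, we obtain $z_0\ll K+(\log N)^{1/4}$.
On the other hand \eqref{sigma} implies $z_0+K\gg(\log N)^{1/2}$. Hence
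$K\gg(\log N)^{1/2}$, which is the last assertion of Theorem \ref{T3}.

\end{document}
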